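\documentclass{article}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rk}{rk}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DdR}{D_{\mathrm{dR}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
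\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Iwasawa algebras and integral points on varieties with non-rigid local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a smooth quasi-projective variety over a number field carrying a non-rigid local system of geometric origin, we prove that the integral points are not Zariski dense. The algebraic input is a faithfulness theorem for Iwasawa algebras with differential operators as coefficients.
\end{abstract}

\section{Introduction}

Stanciu \cite{Sta} classified the primitive ideals of affinoid enveloping algebras. His purpose was to reduce the ideal theory of Iwasawa algebras to the faithfulness of certain modules. In this paper we prove a faithfulness theorem for a larger algebra and use it to establish a case of the Lang--Vojta conjecture. We first recall the earlier results.

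\subsection{Faithful modules for Iwasawa algebras}

Ardakov and Wadsley \cite{AW} proved that affinoid Verma modules are faithful over the Iwasawa algebra of a semisimple $p$-adic group, and Mann \cite{Mann} treated further highest weight modules. Such results have arithmetic consequences, because they force a non-zero element to have a small kernel on large finite dimensional representations. Fu \cite{Fu} used this to count Bianchi modular forms. Zehavi \cite{Ze}, following Coates and Kim \cite{CK}, used it to prove that the Chabauty--Kim method gives finiteness for every projective curve of genus at least two over $\Q$ with a rational point.

\subsection{Integral points and fundamental groups}

Let $X$ be a smooth, geometrically connected, quasi-projective variety over a number field $K\subset\C$. Suppose that $\pi_1(X(\C))$ has a Zariski dense representation in a non-trivial semisimple group. In view of \cite{CDY}, the Lang--Vojta conjecture predicts that the integral points of $X$ are not Zariski dense.

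Two $p$-adic methods bear on this prediction. Kim's method \cite{Kim} was extended to higher dimension in \cite{Had,Hast}, and it requires a large unipotent fundamental group. Kantor \cite{Kan} proposed replacing that group by a relative completion. The method of Lawrence and Venkatesh \cite{LV} requires big monodromy and an inequality between Hodge numbers. Lawrence--Sawin \cite{LS} and Kr\"amer--Maculan \cite{KM} met these requirements for families of subvarieties of an abelian variety, by twisting with characters.

\subsection{Non-rigid local systems}

Fix a smooth projective compactification of $X$ with simple normal crossings boundary. Let $l_1,\dots,l_s\in\pi_1(X(\C))$ be small loops around the boundary components.

\begin{definition}
Let $G$ be a connected semisimple complex group, and let $\rho:\pi_1(X(\C))\to G$ have Zariski dense image. Write $\fg_\rho$ for its adjoint local system.
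\begin{enumerate}[label=\roman*)]
\item We say that $\rho$ is \emph{of geometric origin} if, on a dense open $U\subset X_{\overline K}$, the local system $\fg_\rho$ is a direct summand of $R^if_*\C$ for a smooth projective morphism $f$ to $U$.
\item Let $\cM(X)$ be the moduli variety of homomorphisms $\rho':\pi_1(X(\C))\to G$ such that $\rho'(l_k)$ is conjugate to $\rho(l_k)$ for all $k$. We say that $\rho$ is \emph{rigid} if it is an isolated point of $\cM(X)$.
\end{enumerate}
\end{definition}

Thus rigidity is taken inside the monodromy group, as for the properly rigid representations of \cite{Si92}. Our main result is the following.

\begin{theorem}[Theorem \ref{main}]\label{intromain}
Suppose that $X$ carries a representation of geometric origin which is not rigid. Then $\mathcal X(\cO_{K,S})$ is not Zariski dense in $X$, for any finite set of primes $S$ and any model $\mathcal X$ of finite type over $\cO_{K,S}$.
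\end{theorem}

There is no condition on $G$, on the Hodge numbers, on $\dim X$, or on the monodromy at infinity, which may have infinite order. For curves, the Kodaira--Parshin construction provides such a $\rho$ on a finite \'etale cover of genus at least two, so the theorem contains those of Siegel and Faltings. In higher dimension, Simpson \cite{Si93} constructed families of local systems which do not factor through curves. As an application we prove a Shafarevich-type statement in which reduction with simple singularities is allowed at every prime (Corollary \ref{ade}).

The theorem is not the whole prediction above. It says nothing when all representations of geometric origin are rigid, as happens for lattices of higher rank. It also does not treat components of $\cM(X)$ with no point of geometric origin.

\subsection{Connection to Iwasawa algebras}

We apply the Chabauty--Kim method to the group $G(\hR)$, where $\hR=\overline\Q_p[[x_1,\dots,x_d]]$ parametrises deformations of $\rho$. The argument of \cite{Ze} would need the weak Leopoldt conjecture for the fibres of $\fg_\rho$, which is open. We show instead that Poitou--Tate duality bounds the image of global cohomology in local cohomology, provided that certain asymptotic ranks are invariant under a Tate twist. The Galois action on $\hR$ need not factor through a $p$-adic Lie group. It does take values in an algebra $\hL$ built from an Iwasawa algebra and differential operators, and the invariance follows from the next result.

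\begin{theorem}[Theorems \ref{faithful} and \ref{rank}]
The algebra $\hL$ is prime and Noetherian, and acts faithfully on $\hR$. The normalised rank of a matrix over $\hL$ acting on $\hR/\fm^N$ converges to its Goldie rank as $N\to\infty$.
\end{theorem}

The faithfulness is an analogue of the algebraic independence theorem in \cite{AW}. To apply it we need $\hR$ to be smooth and symplectic. We prove that every branch of $\cM(X)$ at $\rho$ has these properties (Proposition \ref{branch}). For compact $X$ this is an instance of Verbitsky's results on singular hyperk\"ahler varieties \cite{Ve}. For related structure on open varieties, see \cite{BBT}.

\medskip\noindent\textbf{Structure of the paper}

Section \ref{back} lists the results that we quote. Section \ref{alg} studies $\hL$, and Section \ref{gal} deduces the bound on Galois cohomology. Section \ref{def} describes the branches of $\cM(X)$, and Section \ref{loc} turns one of them into a tower of local systems over $\Q$. We prove the main theorem in Section \ref{proof} and give the application in Section \ref{app}.

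\medskip\noindent\textbf{Conventions}

We put $E=\overline\Q_p$ and fix an isomorphism $E\cong\C$. A continuous map from a profinite set to a finite dimensional $E$-vector space is required to take values in a finite dimensional $\Q_p$-subspace. The cyclotomic character is $\chi$, and $G_p$ is the Galois group of $\Q_p$.

We write $R=E[x_1,\dots,x_d]$ with $d\geq1$, and $R_1$ for its linear forms. Its completion at the origin is $\hR$, with maximal ideal $\fm$, and $\ell_N=\dim\hR/\fm^N$. The symbol $o(\cdot)$ refers to $N\to\infty$.

\section{Background}\label{back}

A non-rigid $\rho$ remains non-rigid in some simple adjoint quotient of $G$. We therefore assume, until the end of Section \ref{proof}, that $G$ is simple and adjoint, with Lie algebra $\fg$, and that $\rho$ is of geometric origin.

\subsection{Hodge theory}

On $U$, the local system $\fg_\rho$ is a simple ideal of the Lie algebra of the algebraic monodromy group of $R^if_*\C$. That Lie algebra is a semisimple sub-variation of $\End(R^if_*\C)$ \cite{De1}. Its simple ideals are stable under the Deligne torus by connectedness, and under complex conjugation because the trace form is a polarisation. Hence $\fg_\rho$ underlies a polarised real variation of Hodge structure of weight $0$ on $X$, with quasi-unipotent local monodromy \cite{Schmid}. Let $\sigma$ be the antilinear Cartan involution defining its Hodge metric.

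\begin{proposition}[\cite{Sa,Zu}]\label{zucker}
The group $H^1(X,\fg_\rho)$ carries a functorial real mixed Hodge structure of weights $\geq1$. For a curve $\iota:C\hookrightarrow\overline C$, its weight one part is $H^1(\overline C,\iota_*\fg_\rho)$. This is the space of $L^2$ harmonic $1$-forms for a metric of Poincar\'e type, and it is polarised by the cup product $\omega$.
\end{proposition}

On the weight one part, let $J$ be the Weil operator composed with complex conjugation. It is antilinear, $J^2=-1$, and $\omega(v,Jv)\neq0$ for $v\ne0$. On harmonic forms $J=\pm{*}\sigma$.

\begin{proposition}[\cite{Mo,Si90}]\label{harm}
Let $\rho'\in\cM(X)$ be close to $\rho$.
\begin{enumerate}[label=\roman*)]
\item Its flat $G$-bundle has a unique tame, pure imaginary, pluriharmonic metric. This is compatible with restriction to curves, and for $\rho$ it is the Hodge metric. Near a puncture $z=0$ of a curve, non-zero flat sections $v$ satisfy $|\log\|v\||=o(\log1/|z|)$.
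\item Write $\nabla=\nabla_u+\theta+\theta^*$, with $\nabla_u$ unitary. For $|\lambda|=1$ the connection $\nabla^\lambda=\nabla_u+\lambda\theta+\bar\lambda\theta^*$ is flat and has the same harmonic metric. The Jordan forms of its local monodromies do not depend on $\lambda$.
\end{enumerate}
\end{proposition}

A conjugacy class of $GL(\fg)$ meets $G$ in finitely many classes, each open and closed in the intersection. So the monodromy $\rho'^\lambda$ of $\nabla^\lambda$ again lies in $\cM(X)$. Moreover $\rho^\lambda\cong\rho$, since $\rho$ underlies a variation of Hodge structure.

\subsection{$p$-adic Hodge theory}

\begin{proposition}\label{padic}
Let $Y$ be a smooth geometrically connected variety over a number field, with a rational base point.
\begin{enumerate}[label=\roman*)]
\item \cite[Corollary 8.6]{Pe} Every finite dimensional Galois-stable space of matrix coefficients of $p$-adic representations of $\pi_1(Y_{\overline\Q})$ is de Rham at the places above $p$.
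\item \cite{LZ,DLLZ} Over a $p$-adic field, a local system $\mathbb W$ on $Y$ with one de Rham stalk is de Rham. There is an exact tensor functor $\DdR$ from de Rham local systems to filtered algebraic bundles with flat connection. It commutes with taking stalks and sends $R^if_*\Q_p$ to the Gauss--Manin connection. The space of horizontal sections of $\DdR(\mathbb W)$ has the same dimension as the space of geometric invariants of $\mathbb W$.
\item \cite{Sh,Be,BS} For $x$ close to a given $p$-adic point $y$, parallel transport $\DdR(\mathbb W_x)\to\DdR(\mathbb W_y)$ is induced by an isomorphism $D_{\mathrm{pst}}(\mathbb W_x)\cong D_{\mathrm{pst}}(\mathbb W_y)$ commuting with Frobenius.
\end{enumerate}
\end{proposition}

We also use Faltings's lemma \cite{Fa}. It says that the semisimple Galois representations of given dimension, over a given $p$-adic field and unramified outside a given finite set, are determined by their Frobenius traces at a fixed finite set of other primes.

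\subsection{The Galois action on deformations}\label{galdef}

Through $E\cong\C$, we regard $\fg_\rho$ as a lisse sheaf of Lie algebras on $X_{\overline K}$. It is one of finitely many simple ideals, so after enlarging $K$ it descends to $X$, and is pure of weight $0$. The descent is unique, because $\fg_\rho$ has no non-trivial automorphisms.

The deformations of $\rho$ to Artinian local $E$-algebras are pro-represented by a ring $R^{u}$ with tangent space $H^1(X,\fg_\rho)$. Each deformation has bounded image, so it is a representation of the \'etale fundamental group. Therefore $G_K$ acts on $R^u$. By universality and the absence of automorphisms, $\pi_1(X)$ acts semilinearly on $\fg\otimes R^u$, by Lie algebra automorphisms.

\section{Iwasawa algebras and differential operators}\label{alg}

Let $\fG\subset GL(R_1)$ be a compact subgroup and put $E\fG=E\otimes_{\Z_p}\Z_p[[\fG]]$. We view the elements of $E\fG$ as measures; they act on $R$ by integration. Let $\cD$ be the algebra of differential operators generated by $R$ and the vector fields whose coefficients vanish to order two at the origin. Grading operators by their effect on degree gives $\cD=\bigoplus_{k\geq0}\cD_k$, with $\dim\cD_k<\infty$.

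We define $\Lambda=\cD\otimes E\fG$, with multiplication determined by
$$\mu\cdot D=\sum_jD_j\otimes\phi_j\mu\qquad\text{where }gDg^{-1}=\sum_j\phi_j(g)D_j.$$
This graded algebra acts on $R$. Its completion $\hL=\prod_k\Lambda_k$ contains $\hR$, acts on $\hR$, and preserves every $\fm^N$.

\subsection{Faithfulness}

\begin{theorem}\label{faithful}
The algebra $\Lambda$ acts faithfully on $R$. Hence $\hL$ acts faithfully on $\hR$.
\end{theorem}

\begin{proof}
Suppose that $\sum_iD_i\mu_i$ acts as zero, with the $\mu_i$ linearly independent. Choose a finite extension $L/\Q_p$ with $\fG\subset GL_d(L)$. Let $z\in E^d$ have coordinates that are linearly independent over $L$. Such points are Zariski dense and have trivial stabiliser in $\fG$.

The functions $g\mapsto(gu)(z)$, for $u\in R$, thus separate the points of $\fG$. Let $\mathfrak U\subset\fG$ be open and closed. By the $p$-adic Stone--Weierstrass theorem \cite{Kap}, there is $u\in R$ with $|(gu)(z)-1_{\mathfrak U}(g)|\le|p|$ for all $g$.

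For $v\in R$ and an operator $D$ of order $m$, we have
$$D\circ v^n=\sum_{j=0}^m\binom njv^{n-j}D^{(j)},\qquad D^{(0)}=D,\quad D^{(j+1)}=[D^{(j)},v].$$
Take $v=gu$ and $n=p^k$, and let $k\to\infty$. The binomial coefficients with $j\ge1$ tend to $0$, while $(D^{(j)}gf)(z)$ is bounded in $g$ for each $f\in R$. So
$$\big(Dg(u^{p^k}f)\big)(z)\longrightarrow1_{\mathfrak U}(g)\,(Dgf)(z)$$
uniformly in $g$. It follows that
$$\sum_i\int\phi(g)\,(D_igf)(z)\,d\mu_i(g)=0$$
for all $f\in R$ and all locally constant $\phi$, hence for all continuous $\phi$.

Now write $g^{-1}f=\sum_j\phi_j(g)f_j$, apply this identity to the pairs $(\phi\phi_j,f_j)$, and add. We get $\sum_i(D_if)(z)\mu_i=0$. Therefore $(D_if)(z)=0$ for all $f$ and a dense set of $z$, and so $D_i=0$.
\end{proof}

\begin{lemma}\label{noeth}
The ring $\hL$ is left and right Noetherian.
\end{lemma}

\begin{proof}
We treat left ideals; right ideals are similar. By taking leading terms, it is enough to show that graded left ideals of $\Lambda$ are finitely generated. Filter $\cD$ by the number of vector fields in a product. The associated graded ring is a quotient of $\Sym\cD_1$. So we may replace $\Lambda$ by $\Sym(\cD_1)\otimes E\fG$, multiplied by the same rule.

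Choose a $\fG$-stable lattice $V$ in $\cD_1$, defined over a finite extension of $\Q_p$. For each larger finite extension $L$, put $\Lambda_L=\Sym(V_{\cO_L})\otimes\cO_L[[\fG]]$. Its reduction $\overline\Lambda_L$ modulo the uniformiser lies in
$$\overline\Lambda=\Sym(V_{\overline{\mathbb F}_p})\otimes\overline{\mathbb F}_p[[\fG]],$$
and is a direct summand as a $\overline\Lambda_L$-bimodule. An open subgroup of $\fG$ acts trivially on the reduction of $V$. Hence $\overline\Lambda_L$ and $\overline\Lambda$ are finite over polynomial rings over Iwasawa algebras, and are Noetherian.

Let $I$ be a graded left ideal, and let $\overline I_L\subset\overline\Lambda_L$ be the reduction of $I\cap\Lambda_L$. Choose $L_1$ with $\overline\Lambda\,\overline I_{L_1}$ maximal. For $L\supset L_1$, the direct summand property gives $\overline I_L=\overline\Lambda_L\overline I_{L_1}$. Lift finitely many homogeneous generators of $\overline I_{L_1}$ to $I\cap\Lambda_{L_1}$. Each graded piece of $\Lambda_L$ is $p$-adically complete, so these lifts generate $I\cap\Lambda_L$ for every $L\supset L_1$. Thus they generate $I$.
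\end{proof}

\subsection{Asymptotic ranks}

The next proof adapts the Stafford-type argument by which Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL} show that a simple Noetherian ring has only one rank function. Here faithfulness takes the place of simplicity.

\begin{theorem}\label{rank}
The ring $\hL$ is prime. Let $\mathcal Q$ be its simple Artinian ring of fractions, and let $\rk$ be the rank of matrices over $\mathcal Q$, normalised by $\rk(1)=1$. For every matrix $\Phi$ over $\hL$, the rank of $\Phi$ acting on columns over $\hR/\fm^N$ is $\rk(\Phi)\ell_N+o(\ell_N)$.
\end{theorem}

\begin{proof}
Fix a non-principal ultrafilter on $\mathbb N$. For a finitely generated right $\hL$-module $M$, let $\delta(M)$ be the limit along it of $\dim(M\otimes_{\hL}\hR/\fm^N)/\ell_N$. Then $\delta(\hL)=1$ and $\delta$ is additive on direct sums. For an exact sequence $M'\to M\to M''\to0$ we have
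$$\delta(M'')\le\delta(M)\le\delta(M')+\delta(M'').$$

Let $I$ be a non-zero two-sided ideal. By Theorem \ref{faithful}, $I\hR$ is a non-zero ideal of $\hR$, so $\delta(\hL/I)=0$. Thus $\delta$ vanishes on all unfaithful modules. If $II'=0$ with $I,I'\neq0$, then $1\le\delta(I)+\delta(\hL/I)=0$. Hence $\hL$ is prime.

We claim that $\delta$ vanishes on torsion modules. If not, Lemma \ref{noeth} gives a torsion module $M$ with $\delta(M)>0$ such that $\delta$ vanishes on every proper quotient. This module is faithful. We construct $m_1,m_2,\ldots\in M$ with
$$\delta\big(M^k/(m_1,\dots,m_k)\hL\big)=0\quad\text{for all }k.$$
Given $m_1,\dots,m_k$, their common annihilator $I$ is a non-zero right ideal. Choose $m_{k+1}$ with $m_{k+1}I\ne0$. The exact sequence
$$M/m_{k+1}I\to M^{k+1}/(m_1,\dots,m_{k+1})\hL\to M^k/(m_1,\dots,m_k)\hL\to0$$
completes the induction. It follows that $k\delta(M)\le1$ for all $k$, which is absurd.

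Finally, let $M$ be arbitrary, and let $n$ and $l$ be the lengths of $\mathcal Q$ and $M\otimes\mathcal Q$. Then $M^n\otimes\mathcal Q\cong\mathcal Q^l$. Clearing denominators on the right and on the left gives maps $\hL^l\to M^n$ and $M^n\to\hL^l$ with torsion cokernels. So $\delta(M)=l/n$, whichever ultrafilter was chosen. Apply this to the cokernel of $\Phi$.
\end{proof}

\section{Galois cohomology}\label{gal}

Let $F$ be a number field and $T$ a finite set of places containing those above $p$ and $\infty$. Put $\Gamma=G_{F,T}$. Suppose that $\Gamma$ acts on $\hR$ by $E$-algebra automorphisms and semilinearly on $M=\hR^e$, continuously modulo each $\fm^N$. Write $M_N=M/\fm^NM$, and let $\bar\gamma\in GL(R_1)$ be the linear part of $\gamma$. We assume:
\begin{enumerate}[label=(\alph*)]
\item the standard symmetric form $M\times M\to\hR$ is $\Gamma$-equivariant;
\item each $\gamma$ multiplies $\nu=dx_1\wedge\dots\wedge dx_d$ by a constant;
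\item there is a non-degenerate $\omega\in\wedge^2R_1$ with $\bar\gamma\omega=\chi(\gamma)\omega$ for all $\gamma$.
\end{enumerate}

\begin{theorem}\label{half}
The image of $H^1(\Gamma,M_N)\to\bigoplus_{v\mid p}H^1(F_v,M_N)$ has dimension at most $(\frac12+o(1))[F:\Q]\dim M_N$.
\end{theorem}

We need an elementary lemma.

\begin{lemma}\label{eigen}
Let $\varphi$ be a semilinear automorphism of $M_N$, with linear part $g\in GL(R_1)$.
\begin{enumerate}[label=\roman*)]
\item If $g$ has an eigenvalue which is not a root of unity, then $\dim M_N^\varphi=o(\ell_N)$, uniformly in $\varphi$.
\item If $\varphi^2=1$ and $g\neq1$, then both eigenspaces have dimension $(\frac12+o(1))\dim M_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to the associated graded module $E^e\otimes R$. Choose an eigenvector $t\in R_1$ whose eigenvalue is not a root of unity in i), and is $-1$ in ii). In i), multiplication by $1,t,\dots,t^{k-1}$ embeds the generalised $1$-eigenspace in $k$ different generalised eigenspaces. So its dimension is at most $e\ell_{N+k}/k$, for every $k$. In ii), multiplication by $t$ embeds each eigenspace for $N$ in the other eigenspace for $N+1$.
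\end{proof}

By (c), $\chi(\gamma)$ is a product of two eigenvalues of $\bar\gamma$. So i) applies to some element of each decomposition group at a finite place, and ii) applies to each complex conjugation.

\begin{proof}[Proof of Theorem \ref{half}]
\emph{Step 1: an anti-automorphism.} Let $\fG=\{\bar\gamma:\gamma\in\Gamma\}$. By (c), $\chi$ factors through $\fG$. Let $D\mapsto D^*$ be the formal adjoint with respect to $\nu$. It preserves $\cD$ and commutes with conjugation by $\fG$. Hence $D\mapsto D^*$ and $g\mapsto\chi(g)g^{-1}$ define a graded anti-involution $\tau$ of $\Lambda$. Extend it to $\hL$, and to matrices by transposition.

On $\hR$ we have $\gamma=\exp(\xi_\gamma)\bar\gamma$, for a vector field $\xi_\gamma$ with coefficients in $\fm^2$. By (b) it has divergence zero, so $\xi_\gamma^*=-\xi_\gamma$. By (a), $\gamma$ acts on $M$ as $c_\gamma\exp(\xi_\gamma)\bar\gamma$ with $c_\gamma\in O_e(\hR)$. This is an element of $M_e(\hL)$, and it satisfies
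\begin{equation}\label{tau}
\tau(\gamma)=\chi(\gamma)\gamma^{-1}.
\end{equation}
Its component of degree $k$ is $a_k(\gamma)\otimes\bar\gamma$, with $a_k:\Gamma\to M_e(\cD_k)$ continuous. Integrating, we see that $\Z_p[[\Gamma]]$ acts on $M$ through $M_e(\hL)$, and that $\tau$ restricts to the anti-involution \eqref{tau}.

\emph{Step 2: cocycles.} Some open normal subgroup $\Gamma_1$ acts on all the $M_N$ and on $E(1)$ through pro-$p$ groups. Let $\Gamma'$ be the quotient of $\Gamma$ in which $\Gamma_1$ is replaced by its maximal pro-$p$ quotient. All $1$-cocycles with values in $M_N$ or $M_N^*(1)$ factor through $\Gamma'$. The groups $H^i(\Gamma_1,\mathbb F_p)$ are finite \cite{NSW}, so the augmentation ideal of $\Z_p[[\Gamma']]$ is finitely presented. Thus there is one matrix $\Phi$ over $\Z_p[[\Gamma']]$ whose kernel on columns over either module is the space of cocycles.

By \eqref{tau}, the action of $\Phi$ on $M_N^*(1)$ is dual to the action of $\tau(\Phi)$ on $M_N$. Row rank and column rank agree over $\mathcal Q$, so $\rk\tau(\Phi)=\rk\Phi$. By Theorem \ref{rank}, the two spaces of cocycles have the same dimension up to $o(\ell_N)$. Writing $h^i=\dim H^i(\Gamma,-)$, we obtain
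\begin{equation}\label{sym}
(h^1-h^0)(M_N)=(h^1-h^0)(M_N^*(1))+o(\ell_N).
\end{equation}

\emph{Step 3: duality.} By Lemma \ref{eigen} i), we have $\dim H^0(F_v,M_N)=o(\ell_N)$ for every finite $v\in T$. So $h^0(M_N)=o(\ell_N)$ and, by local duality, $\dim H^2(F_v,M_N^*(1))=o(\ell_N)$. By Poitou--Tate duality \cite{NSW}, the everywhere locally trivial classes in $H^1(\Gamma,M_N)$ are dual to those in $H^2(\Gamma,M_N^*(1))$. They therefore form a space of dimension at least $h^2(M_N^*(1))-o(\ell_N)$.

Using \eqref{sym}, the image that we want to bound has dimension at most
$$(h^1-h^0-h^2)(M_N^*(1))+o(\ell_N).$$
By the global Euler characteristic formula, a complex place contributes $\dim M_N$ to this expression. A real place contributes the dimension of the $(-1)$-eigenspace of complex conjugation. Lemma \ref{eigen} ii) finishes the proof.
\end{proof}

\section{Branches of the moduli space}\label{def}

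Choose a general complete intersection curve $\iota:C\hookrightarrow\overline C$ in $X$, taking $C=X$ if $\dim X=1$. It meets every boundary component transversally, and $\pi_1(C)\to\pi_1(X)$ is surjective. Near $\rho$, the variety $\cM(C)$ is smooth with tangent space $\mathcal H=H^1(\overline C,\iota_*\fg_\rho)$, and $\cM(X)$ is a closed subvariety of it.

\subsection{Variation of the harmonic metric}

For a form $\eta$ with values in $\fg_\rho$, write $\eta=\eta_++\eta_-$ with $\sigma\eta_\pm=\pm\eta_\pm$. We call $\eta_-$ the Hermitian part. For a $1$-form $\eta$ and $|\lambda|=1$, put
$$L_\lambda\eta=\eta_++\lambda\eta_-^{1,0}+\bar\lambda\eta_-^{0,1}.$$

\begin{lemma}\label{vary}
The map $\rho'\mapsto\rho'^\lambda$ on $\cM(C)$ is real differentiable at $\rho$. Its derivative sends an $L^2$ harmonic form $\eta$ to the class of $L_\lambda\eta$.
\end{lemma}

\begin{proof}
Let $t_n\to0^+$, and let $\rho_n\in\cM(C)$ satisfy $(\rho_n-\rho)/t_n\to\eta$ in a chart. It suffices to compute the limit of $(\rho_n^\lambda-\rho^\lambda)/t_n$ along a subsequence. The local monodromy classes are fixed, so we can represent $\rho_n$ by a flat connection $\nabla_n=\nabla+\alpha_n$, where the $\alpha_n$ are supported in a fixed compact set and $\alpha_n/t_n\to\alpha$ smoothly. Let $C_0$ be a compact deformation retract of $C$ whose interior contains these supports. Below, $c$ denotes positive constants independent of $n$.

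Let $h$ be the Hodge metric, and let $he^{s_n}$ be the harmonic metric of $\nabla_n$. The tension field of $h$ with respect to $\nabla_n$ is $O(t_n)$ and vanishes near the punctures. Put $h_u=he^{us_n}$. The formula for the Laplacian of the distance between two maps to a non-positively curved space \cite{SY} gives
\begin{equation}\label{boch}
\Delta|s_n|\geq-ct_n,\qquad\Delta|s_n|^2\geq\frac1c\int_0^1|\nabla_ns_n|_{h_u}^2\,du-ct_n|s_n|,
\end{equation}
and the terms involving $t_n$ may be omitted outside the supports. Near a puncture, $|s_n|$ is subharmonic, and it is $o(\log1/|z|)$ by Proposition \ref{harm}. So it is bounded and extends subharmonically. Put $m_n=\sup|s_n|$.

The maximum principle and the mean value inequality give $m_n\le c(\|s_n\|_{L^2(C_0)}+t_n)$. Since $\nabla$ has no non-zero flat sections on $C_0$, we have $\|s_n\|_{L^2(C_0)}\le c\|\nabla_ns_n\|_{L^2}$ for large $n$. Now integrate the second inequality in \eqref{boch} over $C$. The left side contributes zero, because a bounded subharmonic function puts no mass on a puncture. For $u\le\min(1,m_n^{-1})$ the metrics $h_u$ and $h$ are uniformly comparable, so
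$$\min(1,m_n^{-1})\,\|\nabla_ns_n\|_{L^2}^2\le ct_nm_n.$$
Together these give $m_n^2\le c\,(t_nm_n\max(1,m_n)+t_n^2)$. Hence $m_n=O(t_n)$ and $\|\nabla_ns_n\|_{L^2}=O(t_n)$. By elliptic regularity, a subsequence of $s_n/t_n$ converges smoothly on compact sets to a bounded section $s$ with $\nabla s\in L^2$.

After the gauge transformation $e^{s_n/2}$, the connection $\nabla_n$ has harmonic metric $h$. It then has the form $\nabla+t_n\eta'+o(t_n)$ on compact sets, where $\eta'=\alpha-\frac12\nabla s$. Consequently $\nabla_n^\lambda=\nabla^\lambda+t_nL_\lambda\eta'+o(t_n)$.

It remains to compare $\eta'$ with $\eta$. By Proposition \ref{zucker}, $\eta'=\eta+\nabla w$ with $w\in L^2$. Linearising the harmonic metric equation shows that the Hermitian part of $\nabla^*\eta'$ vanishes. As $h$ is harmonic, $\nabla^*\nabla$ commutes with $\sigma$, and so $\nabla^*\nabla w_-=0$. The metric on $C$ is complete, so $w_-$ is flat and therefore zero. Then $L_\lambda\nabla w=\nabla^\lambda w$, and $L_\lambda\eta'$ is cohomologous to $L_\lambda\eta$.
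\end{proof}

\begin{proposition}\label{cone}
The tangent cone $Q\subset\mathcal H$ of $\cM(X)$ at $\rho$ is, as a set, a finite union of $J$-stable linear subspaces.
\end{proposition}

\begin{proof}
Apply Lemma \ref{vary} at $\rho$ with $\lambda=i$, and at $\rho^i$ with $\lambda=-i$. The two maps are mutually inverse and preserve $\cM(X)$. The tangent cone is the set of limits of rescaled secants. So $L_i$ induces a real linear isomorphism carrying $Q$ onto the tangent cone at $\rho^i$, which is stable under complex scalars.

We have $L_i\eta=\eta_+-*\eta_-$, and hence $L_i(i{*}\sigma\eta)=iL_i\eta$. Thus $Q$ is stable under $\exp(t\,iJ)$ for real $t$, as well as under $\C^\times$. These generate the multiplicative group of the quaternions $\C\oplus\C J$. That group is connected, so it preserves each irreducible component $Z$ of $Q$.

Since $i$ and $J$ are conjugate in this group, $Z$ is complex analytic for both complex structures. We now argue as in \cite{Ve}. At a general point of $Z$, the second fundamental form $B$ is bilinear for both structures, so
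$$iJ\,B(u,v)=B(iu,Jv)=Ji\,B(u,v).$$
Thus $B=0$. So the cone $Z$ is a linear subspace.
\end{proof}

\subsection{The Galois action on a branch}

\begin{proposition}\label{branch}
Suppose that $\rho$ is not rigid. After enlarging $K$, there is a $G_K$-equivariant surjection $R^u\to\hR$, with $d\geq2$, such that:
\begin{enumerate}[label=\roman*)]
\item the tangent space $R_1^*$ is a $J$-stable subspace of the weight one part of $H^1(X,\fg_\rho)$;
\item some Frobenius element acts on $R_1$ with eigenvalues of weight $-1$;
\item $G_K$ multiplies $\nu=dx_1\wedge\dots\wedge dx_d$ by $\chi^{d/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarge $K$ so that $C$ and its punctures are defined over $K$. As in Section \ref{galdef}, $G_K$ acts on the completed local ring $R_C$ of $\cM(C)$, and preserves the ideal of $\cM(X)$. At a good prime, $\mathcal H$ is pure of weight $1$ \cite{De2}. So $\fm_{R_C}^n/\fm_{R_C}^{n+1}$ is pure of weight $-n$, and Frobenius weights identify $R_C$ with the completion of $\Sym\mathcal H^*$. In these coordinates every Galois-stable ideal is homogeneous. Hence the reduced formal germ of $\cM(X)$ is the cone $Q$.

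By Proposition \ref{cone}, $Q$ has a component $Z\neq0$ which is a $J$-stable linear subspace. Enlarge $K$ so that $Z$ is stable, and let $\hR$ be its completed local ring. This gives ii). It also gives i), because $H^1(X,\fg_\rho)\to H^1(C,\fg_\rho)$ is injective and strict for the weight filtration.

The derivations of $R_C$ with values in an Artinian quotient $B$ are the classes in $H^1(\overline C,\iota_*(\fg\otimes B))$, for the corresponding deformation. Cup product and the Killing form pair these into $H^2(\overline C,B)=B(-1)$. This defines Goldman's $2$-form on $R_C$, which $G_K$ multiplies by $\chi$. It has weight $-2$, so in our coordinates it is the constant form $\omega$. Since $\omega(v,Jv)\neq0$ for $v\ne0$, it is non-degenerate on $Z$. Its top power on $Z$ is a non-zero multiple of $\nu$, which gives iii).
\end{proof}

\section{A tower of local systems over $\Q$}\label{loc}

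In this section and the next, we assume that $\rho$ is not rigid and that $\mathcal X(\cO_{K,S})$ is Zariski dense. We will reach a contradiction.

\subsection{Descent to $\Q$}

Consider the Zariski closure of the integral points in the Weil restriction of $X$ to $\Q$. One of its components dominates $X$. It is geometrically irreducible, since it has dense rational points. Let $Y$ be a projective resolution of this component. After inverting finitely many primes, $Y$ has a smooth model $\mathcal Y$ with a Zariski dense set $\Sigma$ of integral points. Fix $b\in\Sigma$, choose for $p$ any prime that has not been inverted, and apply Proposition \ref{branch} to $X$.

The image of $\Pi=\pi_1(Y_{\overline\Q},b)$ in $\pi_1(X_{\overline K})$ has finite index. So $\rho$ remains Zariski dense on $Y$, and $H^1(X,\fg_\rho)\to H^1(Y,\fg_\rho)$ is injective. Hence $\hR$ is also a quotient of the deformation ring of $\rho$ on $Y$. Let $G_F\subset G_\Q$ be the stabiliser of the pair formed by $\fg_\rho$ and this quotient. It is an open subgroup, and $\pi_1(Y_F)$ acts semilinearly on $M=\fg\otimes\hR$.

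\begin{lemma}\label{abc}
The action of $G_F$ on $\hR$ satisfies conditions (b) and (c) of Section \ref{gal}.
\end{lemma}

\begin{proof}
For $\gamma\in G_F$, the unit $\gamma\nu/\nu$ is fixed by an open subgroup, by Proposition \ref{branch} iii). By ii) it is constant.

For (c), choose a curve $C'\subset Y$ over $\Q$ whose geometric fundamental group surjects onto $\Pi$. By i) and functoriality, $R_1^*$ embeds as a $J$-stable subspace of the weight one part of $H^1(C',\fg_\rho)$. The cup product on $C'$ is therefore non-degenerate on $R_1^*$. It is $G_F$-equivariant, with values in $E(-1)$.
\end{proof}

Let $W_N$ and $B_N$ be the representations of $\pi_1(Y)$ induced from $M_N$ and $\hR/\fm^N$. They are direct sums indexed by $G_\Q/G_F$, and $W_N$ is a Lie algebra over the ring $B_N$. Let $H_N^+$ be the algebraic group of $B_N$-linear Lie algebra automorphisms of $W_N$. Its Lie algebra is $\ad W_N\cong W_N$. Let $H_N\subset H_N^+$ be the Zariski closure of the image of $\Pi$.

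\subsection{Monodromy and ramification}

\begin{lemma}\label{mono}
The group $H_N$ is connected and perfect, and is an extension of the semisimple group $H_1$ by a unipotent group. Moreover $\dim H_N=\dim W_N-o(\ell_N)$.
\end{lemma}

\begin{proof}
Group the summands of $W_N$ according to the isomorphism class $k$ of the underlying conjugate of $\fg_\rho$. For each class, the corresponding conjugates of $\hR$ are distinct $d$-dimensional quotient domains of one deformation ring. So the image $B^{(k)}$ of that ring, in the product of their truncations, has codimension $O(N^{d-1})$. It suffices to prove that $H_N=\prod_kG(B^{(k)})$.

For $N=1$ this is Goursat's lemma. In general, let $\fm_k$ be the maximal ideal of $B^{(k)}$. The image of $\ker(H_N\to H_1)$ in $\bigoplus_k\fg\otimes\fm_k/\fm_k^2$ is an $H_1$-submodule, so it equals $\bigoplus_k\fg\otimes V_k$ for some subspaces $V_k$. Suppose that some $V_k$ is proper. Then there is a surjection $B^{(k)}\to E[\epsilon]$ for which $H_N\to G(E[\epsilon])$ factors through the reductive group $H_1$. This first order deformation is trivial, contrary to universality. So $V_k=\fm_k/\fm_k^2$ for all $k$. As $[\fg,\fg]=\fg$, commutators give all the deeper layers.
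\end{proof}

\begin{lemma}\label{ram}
The representations $W_N$ and $B_N$ are continuous and de Rham at $p$. There is a finite set $T\ni p$, independent of $N$, such that they extend to $\mathcal Y[1/T]$.
\end{lemma}

\begin{proof}
By Lemma \ref{mono}, the image of $\Pi$ in $\End(M_N)$ spans $\End(\fg)\otimes\hR/\fm^N$. The dual of this algebra is a $G_F$-stable space of matrix coefficients. So it is continuous, and it is de Rham by Proposition \ref{padic} i). The algebra contains $\ad M_N$ and $\hR/\fm^N$ as subrepresentations. Proposition \ref{padic} ii) now gives the first assertion.

The action of $\pi_1(Y)$ on $W_N$ and $B_N$ is determined by its conjugation action on the image of $\Pi$ in $\varprojlim H_N(E)$. This image is virtually pro-$p$. Let $T$ contain the primes dividing its order, and those at which $Y$ or a chosen normal crossings compactification has bad reduction. The second assertion then follows from specialisation of the prime-to-$v$ fundamental group at each $v\notin T$ \cite[XIII]{SGA}.
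\end{proof}

\section{Proof of the main theorem}\label{proof}

Choose an ultrafilter on $\Sigma$ containing the complement of every proper closed subset of $Y$. ``Almost all $x$'' refers to this ultrafilter. For a map $f$ from $\Sigma$ to a variety over $E$, let $\cl(f)$ be the smallest closed subvariety containing $f(x)$ for almost all $x$. It is irreducible, and a morphism $q$ induces a dominant map $\cl(f)\to\cl(q\circ f)$. Since $\mathcal Y(\Z_p)$ is compact, the ultrafilter converges to a point $y\in\mathcal Y(\Z_p)$.

\subsection{Varieties of Galois representations}

Put $\Gamma=G_{\Q,T}$. For each $x\in\Sigma$ choose an \'etale path from $b$ to $x$. The stalk at $x$ becomes a representation $r_x:\Gamma\to GL(W_N)$, with $r_x(\gamma)\in H_N\,r_b(\gamma)$ for all $\gamma$. In the same way, $y$ gives a representation $r_y$ of $G_p$.

\begin{lemma}\label{finite}
For each $N$, the functions $r_x:\Gamma\to\End(W_N)$ span a finite dimensional space.
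\end{lemma}

\begin{proof}
The $r_x$ take values in one compact $p$-adic Lie group. By Hermite--Minkowski, they factor through one topologically finitely generated quotient of $\Gamma$. Let $\Gamma_0$ be a dense finitely generated subgroup of this quotient. The trace of a Frobenius at $v\notin T$ depends only on $x$ modulo $v$. By Faltings's lemma, the $r_x$ therefore have only finitely many composition factors in all. Their common annihilator $I\subset E[\Gamma_0]$ has finite codimension. As $E[\Gamma_0]$ is finitely generated, so does $I^{\dim W_N}$, and this ideal kills every $r_x$.
\end{proof}

Let $\cS_N=\cl(x\mapsto r_x)$, taken in this finite dimensional space. Its points over $E$ or $E[\epsilon]$ are continuous representations $r$ with $r(\gamma)\in H_N\,r_b(\gamma)$, since these are closed conditions. The maps $\cS_{N+1}\to\cS_N$ are dominant. For $r\in\cS_N(E)$, let $\loc(r)$ be the dimension of the image of
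$$H^1(\Gamma,W_N)\to H^1(G_p,W_N),$$
where $\Gamma$ acts through $r$. We will prove the following lower bound.

\begin{proposition}\label{lower}
There is $c>0$ such that, for all large $N$, we have $\loc(r)\geq(\frac12+c)\dim W_N$ on a dense open subset $\cS_N^\circ\subset\cS_N$.
\end{proposition}

\subsection{The period map}

Fix $N$, and drop it from $W_N$, $H_N$ and $H_N^+$. Consider the representations $r_x|_{G_p}$ for $x\in\Sigma$, together with $r_y$, $B_N$ and $E(1)$. By Lemma \ref{finite}, they generate the category of representations of a linear algebraic group $\mathbf G_p$, the Zariski closure of $G_p$. All of them are de Rham.

Since $E$ is algebraically closed, we may identify $\DdR$ with the forgetful fibre functor on this category. The Hodge filtration is then given by a cocharacter of $\mathbf G_p$. A suitable linear power of the Frobenius on $D_{\mathrm{pst}}$ is an element $\varphi$ of the identity component of $\mathbf G_p$. Every $r\in\cS_N$ restricts to a representation of $\mathbf G_p$. Both $r(\varphi)$ and the Hodge flag $\Fil(r)$ depend algebraically on $r$.

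For $x$ near $y$, parallel transport from $x$ to $y$ gives an automorphism $t_x$ of $W$. It lies in $H^+$, because the bracket and the action of $B_N$ are horizontal. By Proposition \ref{padic} iii),
\begin{equation}\label{frob}
t_x\,r_x(\varphi)\,t_x^{-1}=r_y(\varphi).
\end{equation}
The period map is $x\mapsto t_x\Fil(r_x)$. Put $\mathcal P=\cl(x\mapsto t_x\Fil(r_x))$.

\begin{lemma}\label{dgal}
The differential Galois group of $\DdR(W)$ at $y$ is $H$.
\end{lemma}

\begin{proof}
Call it $H'$. Apply Proposition \ref{padic} ii) to the tensor constructions on $W$. It shows that $H'$ and $H$ have the same invariant tensors. By Chevalley's theorem, a group without non-trivial characters is the stabiliser of its invariant tensors, and the same holds for a reductive group. Thus $H'\subset H$.

On a dense open set, $\DdR(W_1)$ is a sum of summands of tensor constructions on Gauss--Manin connections. So it is semisimple \cite{De1}. The image of $H'$ in $H_1$ is therefore reductive, and it equals $H_1$. Hence $H'$ is an extension of $H_1$ by a unipotent group. It has no non-trivial characters, so $H'=H$.
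\end{proof}

The next lemma is a form of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. We follow their argument, adapted to $p$-adic points.

\begin{lemma}\label{ax}
We have $\dim\mathcal P\geq\dim H-\dim Y-\dim\Fil^0W$.
\end{lemma}

\begin{proof}
In the frame bundle of $\DdR(W)$, let $P$ be the Zariski closure of the horizontal section given by parallel transport to $y$. By Lemma \ref{dgal}, $P\to Y$ is an $H$-torsor with flat connection, and all of its leaves are Zariski dense. Let $\Omega$ be the connection form, with values in $\fh=\Lie H$. Let $V\subset P$ be the closure $\cl$ of the horizontal section. It dominates $Y$.

Transporting the Hodge filtration by a frame is a morphism from $P$ to a flag variety, and it maps $V$ dominantly to $\mathcal P$. The map $\ad:W\to\End W$ is strict for the Hodge filtrations. So the stabiliser of a Hodge flag in $H$ has dimension at most $\dim\Fil^0W$, and the fibres of the morphism have dimension at most $\dim Y+\dim\Fil^0W$. It is therefore enough to show that $\dim V\geq\dim H$.

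Choose a finite extension $L/\Q_p$ over which everything is defined. Let $\mathcal T$ be the space of $L$-derivations of $L(V)$, and let $\mathcal N\subset\mathcal T$ be the kernel of $\Omega$. We claim that a function killed by $\mathcal N$ is constant. Let $\cO$ be the ring of germs of $L$-valued analytic functions at $y$, and let $\mathfrak q$ be the prime ideal of germs vanishing at almost all $x$. The horizontal section embeds $L(V)$ in the fraction field of $\cO/\mathfrak q$. By Noether normalisation, this field is finite over a field of meromorphic germs. The partial derivatives of the latter extend to it, and their common constants are algebraic over $L$. They are tangent to the horizontal section, so on $L(V)$ they are linear combinations of elements of $\mathcal N$. As $V$ is geometrically irreducible, the claim follows.

For $\xi\in\mathcal N$ and $\eta\in\mathcal T$, flatness gives $\xi(\Omega(\eta))=\Omega([\xi,\eta])$. So the subspace $\Omega(\mathcal T)\subset L(V)\otimes\fh$ is stable under $\mathcal N$. By the claim, its reduced echelon basis is constant. Thus $\Omega(\mathcal T)=L(V)\otimes\fh'$ for a subspace $\fh'\subset\fh$, which is a Lie subalgebra by flatness.

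Let $H'$ be the smallest algebraic subgroup whose Lie algebra contains $\fh'$, and let $V'$ be the closure of the $H'$-orbit of $V$. At a general point, the tangent space of $V'$ surjects onto that of $Y$, contains the vertical directions $\Lie H'$, and is mapped into $\Lie H'$ by $\Omega$. So it contains the horizontal directions. Hence $V'$ contains a leaf, and $V'=P$. This forces $H'=H$. By Chevalley's theorem on algebraic hulls, $\fh'\supset[\fh,\fh]=\fh$. Therefore $\dim V\geq\dim\fh$.
\end{proof}

\begin{lemma}\label{hodge}
There is $c'>0$ such that $\dim\Fil^0W_N\le(\frac12-c')\dim W_N$ for all large $N$.
\end{lemma}

\begin{proof}
We may treat each summand separately, and pass to $\bigoplus_{n<N}\fg\otimes\Sym^nR_1$. Let the Hodge degrees of $\fg$ be at most $k$. By Lemma \ref{abc}, $R_1$ has a symplectic basis $u_j,v_j$ of Hodge degrees $a_j$ and $-1-a_j$. Exchanging all $u_j$ and $v_j$ sends a monomial of degree $n$ and Hodge degree $a$ to one of Hodge degree $-n-a$.

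Only monomials with $a\geq-k$ contribute to $\Fil^0$. There are equally many with $-n-a\geq-k$, and the two sets are disjoint once $n>2k$. So it suffices to show that a positive proportion of monomials lies in neither set. For small $\varepsilon>0$ and large $N$, this holds for the product of $(u_1v_1)^{\lfloor N/4\rfloor}$ with any monomial of degree less than $\varepsilon N$. There are $(\varepsilon^d+o(1))\ell_N$ such products.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\cS'=\cl(x\mapsto(r_x,t_x))\subset\cS_N\times H^+$. It dominates $\cS_N$, and the map $\Psi(r,t)=t\Fil(r)$ makes it dominate $\mathcal P$. At a general point $(r,t)$, the derivative of $\Psi$ therefore has rank at least $\dim\mathcal P$.

A tangent vector to $\cS'$ is a pair $(r_\epsilon,t_\epsilon)$ over $E[\epsilon]$ which satisfies \eqref{frob}. We have $r_\epsilon=(1+\epsilon\ad z)r$ for a cocycle $z:\Gamma\to W$. The vectors for which $z|_{G_p}$ is a coboundary form a subspace of codimension at most $\loc(r)$. For such a vector, $r_\epsilon=uru^{-1}$ on $G_p$, and hence on $\mathbf G_p$, for some $u\in1+\epsilon\ad W$. Write $t_\epsilon u=(1+\epsilon\ad w)t$ with $w\in W$. Equation \eqref{frob} shows that $w$ is fixed by $r_y(\varphi)$, and
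$$\Psi(r_\epsilon,t_\epsilon)=(1+\epsilon\ad w)\Psi(r,t).$$
We conclude that $\dim\mathcal P\le\loc(r)+\dim W^{r_y(\varphi)}$ for $r$ in a dense open subset of $\cS_N$.

The element $\varphi$ preserves each summand of $W$, and acts on $E(1)$ by a non-trivial power of $p$. By condition (c) and Lemma \ref{eigen} i), we have $\dim W^{r_y(\varphi)}=o(\ell_N)$. Lemmas \ref{mono}, \ref{ax} and \ref{hodge} now give
$$\loc(r)\geq\dim W_N-\dim\Fil^0W_N-o(\ell_N)\geq(\tfrac12+c'-o(1))\dim W_N.\qedhere$$
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{main}
If $X$ carries a non-rigid representation of geometric origin, then $\mathcal X(\cO_{K,S})$ is not Zariski dense.
\end{theorem}

\begin{proof}
Suppose otherwise, and construct the tower $(\cS_N)$ as above. The tower and its open subsets $\cS_N^\circ$ are defined over a countable subfield of $E$. The union of the function fields of the $\cS_N$ over this subfield is countable, so it embeds in the uncountable algebraically closed field $E$. This gives compatible points $r_N\in\cS_N(E)$, with $r_N\in\cS_N^\circ$ for all large $N$.

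These points define an action of $\Gamma$ on $\varprojlim W_N$. It is induced from an action of $G_{F,T}$ on $M=\fg\otimes\hR$, which is semilinear over the original action on $\hR$ and respects the bracket. It therefore preserves the Killing form, which is condition (a). Conditions (b) and (c) hold by Lemma \ref{abc}. By Theorem \ref{half} and Shapiro's lemma,
$$\loc(r_N)\le(\tfrac12+o(1))\dim W_N.$$
This contradicts Proposition \ref{lower}.
\end{proof}

\section{Hypersurfaces with simple singularities}\label{app}

Let $A$ be an abelian variety of odd dimension $g\geq3$ over $K$, with a very ample line bundle $\mathcal L$. Let $B\subset|\mathcal L|$ be the open set of hypersurfaces $D_t$ with at worst simple (ADE) singularities, and let $\mathcal B$ be a model of $B$ over $\cO_{K,S}$. The theorem of \cite{LS} concerns hypersurfaces with good reduction outside $S$. Here we allow simple singularities in the reduction at all primes, and fix the cohomology modulo $m$ instead. The local systems that we use are those of \cite{Si93,LS}.

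\begin{corollary}\label{ade}
Let $m\geq3$ and let $\Xi$ be a finite $G_K$-module. The points $t\in\mathcal B(\cO_{K,S})$ such that $D_t$ is smooth and $H^{g-1}(D_{t,\overline K},\Z/m)\cong\Xi$ are not Zariski dense.
\end{corollary}

\begin{proof}
Suppose that they are dense, and enlarge $K$ so that $\Xi$ is trivial. Over the locus $B^{\mathrm{sm}}$ of smooth hypersurfaces, consider the finite \'etale cover trivialising the cohomology modulo $m$. The points lift to it, and are dense in one geometrically connected component. Let $X$ be a projective resolution of the normalisation of $B$ in that component. It is proper over $B$, so it has dense integral points after enlarging $S$.

For a character $\psi$ of $\pi_1(A(\C))$, let $\mathbb V_\psi$ be the local system on $B^{\mathrm{sm}}$ with fibres $H^{g-1}(D_t,\psi)$. For $\psi\ne1$ we have $H^*(A,\psi)=0$, so $D_t$ has no other cohomology with coefficients in $\psi$. Thus the $\mathbb V_\psi$ with $\psi\neq1$ form an algebraic family, of rank $n$ equal to the Euler characteristic of $D_t$. We check that some member contradicts Theorem \ref{main}.

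\emph{Extension to $X$.} Simple singularities of even dimension have definite Milnor lattices. Near any point of $B$, the local system $\mathbb V_\psi$ is therefore the sum of a constant one and the vanishing cohomology. The latter has finite monodromy and does not depend on $\psi$. A small loop around a divisor of $X$ thus acts on $H^{g-1}(D_t,\Z)$ with finite order and trivially modulo $m$. By Minkowski's lemma it acts trivially. So it acts trivially on every $\mathbb V_\psi$.

\emph{Monodromy.} Let $\psi\ne1$ have finite order. Then $\mathbb V_\psi$ is a summand of the cohomology of a smooth projective family. By Lefschetz theory, its monodromy is generated by reflections in vanishing cycles, which span the fibre and are conjugate up to scalars. It preserves a non-degenerate Hermitian form, so it is irreducible. It is infinite, because the Hodge types $(g-1,0)$ and $(0,g-1)$ both occur.

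The identity component of the Zariski closure is thus non-trivial and semisimple. It acts irreducibly. Indeed, a reflection cannot move an isotypic summand of dimension greater than one, and it is not a tensor product of two operators of size greater than one. By \cite[Theorem 1.4]{Katz}, this identity component is $SL_n$ or $SO_n$. The determinant of $\mathbb V_\psi$ is the sign character of the reflections, for every $\psi$, and it is trivial on $X$.

The nearby cycles for $\psi$ are the untwisted ones tensored with $\psi$. So the eigenvalues of local monodromy at infinity lie in a finite set independent of $\psi$, and the conjugacy classes are constant for $\psi$ in a dense open set. If some torsion character in this set gives $SL_n$, choose it. Otherwise the family is orthogonal, by density of torsion characters, and we choose any torsion character in the set. In both cases, the nearby members are deformations inside the monodromy group with fixed local monodromy.

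\emph{Non-rigidity.} It remains to see that the traces of $\mathbb V_\psi$ on $X$ depend on $\psi$. Let $\psi\to1$ along a formal arc. The limit is a subquotient of rank $n$ of $H^{g-1}(D_t,\C)$, which is the sum of the vanishing cohomology and a trivial representation. With $\beta=\dim H^{g-1}(D_t,\C)$, the vanishing cohomology has rank $\beta-\binom{2g}{g-1}$, whereas
$$n=\beta-2\binom{2g-1}{g-2}>\beta-\binom{2g}{g-1}.$$
So the limit has a trivial constituent. Our chosen member is irreducible on $X$ of rank $n>1$, so the traces are not constant.
\end{proof}

\end{document}
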